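\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\UU}{\mathcal{U}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}

\title[Curves of bounded embedding dimension]{Disconnectedness of the Moduli Stack of Reduced Curves of Bounded Embedding Dimension}
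\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14H10, secondary: 14B07, 14H20}

\begin{document}

\begin{abstract}
We prove that for infinitely many $N$ the moduli stack of reduced connected curves of genus $g$ and embedding dimension at most $N$ has an unbounded number of connected components as $g$ varies. The new components contain no smoothable curve. They come from cones over mutually unbiased bases.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic zero, and let $\UU_{g,n}$ be the stack of reduced, connected, proper $n$-pointed curves of arithmetic genus $g$ over $k$. It is algebraic and locally of finite type \cite[Theorem B.1]{Smyth}. The curves whose Zariski tangent spaces all have dimension at most $N$ form an open substack $\UU^{\le N}_{g,n}$.

Mumford \cite{Mumford} and Pinkham \cite{Pinkham} showed that $\UU_{g,n}$ can have irreducible components containing no smooth curve. Nevertheless, Bozlee \cite{Bozlee24} used Ishii's territories \cite{Ishii} to prove that $\UU_{g,n}$ is connected, and later that every irreducible component meets the smoothable one \cite{Bozlee26}. His paths may raise the embedding dimension. Hartshorne's connectedness theorem for Hilbert schemes \cite{Hartshorne66} has the opposite feature: its paths stay in a fixed ambient space, but pass through non-reduced schemes. It is natural to ask whether one can keep both the reducedness and the bound on the embedding dimension, that is, whether $\UU^{\le N}_{g,n}$ is connected. This is a local counterpart of the connectedness questions for projective curves surveyed in \cite{Hartshorne01}.

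For $N\le 3$ the answer is yes, because all such curves are smoothable \cite{Schaps}, \cite[Corollary 29.10]{Hartshorne10}. We show that in general the answer is no.

\begin{theorem}\label{thm:main}
Let $N>30000$ be a prime with $N\equiv 2 \pmod 3$, and let $n\ge 0$.
\begin{enumerate}
\item If $g=3\bigl(\binom{N+1}{2}-j\bigr)$ with $2\le j\le N/10$, then $\UU^{\le N}_{g,n}$ has a connected component containing no smoothable curve. In particular, it is disconnected.
\item There is a constant $c_N>0$ such that for all sufficiently large $g$ divisible by $3$, the stack $\UU^{\le N}_{g,n}$ has at least $c_N\,g^{\lfloor N/10\rfloor-2}$ such components.
\end{enumerate}
\end{theorem}

Thus there are curve singularities in $N$-space that cannot be removed by any sequence of deformations and specializations of a suitable projective curve, as long as it stays reduced and locally embeddable in $N$-space. There is also an embedded form of the result.

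\begin{corollary}\label{cor:hilb}
For $N$ as above, the Hilbert scheme of reduced connected curves in $\PP^N$ has a connected component whose points form a single $\mathrm{PGL}_{N+1}$-orbit of non-smoothable unions of lines.
\end{corollary}

Our singularities are unions of smooth branches whose tangent lines lie on no quadric and fail by a number $h$ to impose independent conditions on cubics. If $h$ is large enough, these coincidences prevent the tangent lines from moving and the singularity from breaking up. The use of deformations of non-positive degree for such a purpose goes back to Pinkham \cite{Pinkham}, Greuel \cite{Greuel}, and Iarrobino and Emsalem \cite{IE}, and by itself it produces only irreducible components. The new point is a control on specializations. A degeneration of the tangent lines forces them onto at least $N-1$ quadrics, whereas a limit of embedding dimension $N$ allows at most $h$. We therefore need configurations that are held in place by fewer than $N-1$ coincidences. We find them among the mutually unbiased bases of Ivanovi\'c \cite{Ivanovic} and Wootters and Fields \cite{WF}.

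We do not determine the least $N$ for which connectedness fails; the case $N=4$ remains open. The curves we construct are reducible.

\section{Background: singularities with prescribed tangent lines}

If $x$ is a reduced curve singularity with $m$ branches and delta invariant $\delta$, its \emph{genus} is $g(x)=\delta-m+1\ge 0$. We call a point $x$ of a curve $X$ \emph{separating} if, after normalizing $X$ at $x$ only, the preimages of $x$ lie on distinct connected components.

\begin{lemma}\label{lem:genus}
Let $X$ be a reduced, connected, proper curve of genus $g$ over an algebraically closed field. Let $x_1,\dots,x_s$ be distinct singular points with $\sum_j g(x_j)=g$. Then each $x_j$ is separating, and all other singular points have genus $0$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the connected bipartite graph with a vertex for each irreducible component and each singular point, and an edge for each branch at a singular point. The normalization sequence gives
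\[
g=\sum_{C}g(\widetilde C)+\sum_x g(x)+b_1(\Lambda),
\]
where $\widetilde C$ runs over the components of the normalization. All terms are non-negative. Hence the other singular points have genus $0$ and $\Lambda$ is a tree.
\end{proof}

Let $P_j$ be the space of forms of degree $j$ in $z=(z_1,\dots,z_N)$ over $k$, with $P_j=0$ for $j<0$. A \emph{configuration} is a list $\Gamma=(v_1,\dots,v_r)$ of pairwise linearly independent vectors in $k^N$. Write $E_j\subseteq k^r$ for the image of $P_j$ under evaluation at $\Gamma$, and $J\subseteq P_3$ for the space of cubics vanishing on $\Gamma$.

\begin{definition}
A configuration is \emph{admissible of defect $h$} if $P_2\to k^r$ is injective, $E_3$ has codimension $h$ in $k^r$, and $E_4=k^r$.
\end{definition}

In this case $P_j\to k^r$ is injective for $j\le 2$ and surjective for $j\ge 4$. Fix an admissible $\Gamma$. For a $k$-algebra $S$, put $A_S=\prod_{i=1}^r S[[t]]$. A \emph{$\Gamma$-parametrization over $S$} is a tuple $\gamma=(\gamma_1,\dots,\gamma_r)$ with
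\[
\gamma_i\in v_it+t^2S[[t]]^N .
\]
Let $R_\gamma$ be the image of $S[[z]]\to A_S$, $f\mapsto f(\gamma)$.

\begin{lemma}\label{lem:structure}
Let $\pp\subseteq R_\gamma$ be the ideal generated by $z_1,\dots,z_N$.
\begin{enumerate}
\item For all $j\ge0$ we have $\pp^j=R_\gamma\cap t^jA_S$, and taking the coefficient of $t^j$ identifies $\pp^j/\pp^{j+1}$ with $E_j\otimes S$. For $j\ge 4$ we have $\pp^j=t^jA_S$.
\item The $S$-module $A_S/R_\gamma$ is free of rank $3r-1-N-\binom{N+1}{2}+h$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $f\in P_j$, then $f(\gamma)=(f(v_i))_i\,t^j+O(t^{j+1})$. Successive approximation therefore gives $\pp^j=t^jA_S$ for $j\ge 4$. The cubics in $J$ map into $t^4A_S$. So $R_\gamma/t^4A_S$ is spanned by the images of the monomials of degree at most $2$ and of a basis of $P_3/J$. The leading terms of these elements form a basis of $\bigoplus_{j\le 3}E_jt^j$. Both assertions follow.
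\end{proof}

In particular, for Noetherian $S$ the ring $R_\gamma$ is flat over $S$, and its formation commutes with passing to quotients of $S$.

\begin{definition}
A point of a reduced curve over an algebraically closed field $L\supseteq k$ has \emph{type $\Gamma$} if its complete local ring is isomorphic to $R_\gamma$ for some $\Gamma$-parametrization $\gamma$ over $L$.
\end{definition}

Equivalently, the point has embedding dimension $N$ and consists of $r$ smooth branches whose tangent lines are projectively equivalent to those spanned by $\Gamma$. This condition is unaffected by extension of the algebraically closed field. By Lemma \ref{lem:structure}, such a point has genus
\begin{equation}\label{eq:genus}
g(\Gamma)=2r-N-\binom{N+1}{2}+h .
\end{equation}

We will need one more condition. For $q\in P_3$ and $\beta=(\beta_1,\dots,\beta_r)\in(k^N)^r$, put
\[
dq(\beta)=\bigl(\nabla q(v_i)\cdot\beta_i\bigr)_i\in k^r .
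\]

\begin{definition}
We call $\beta$ a \emph{motion of degree $\nu$} if $dq(\beta)\in E_{\nu+2}$ for all $q\in J$. It is \emph{trivial} if there is $F\in (P_\nu)^N$ with $\beta_i\equiv F(v_i)\pmod{kv_i}$ for all $i$. The configuration $\Gamma$ is \emph{stiff} if all motions of all degrees $\nu\le 1$ are trivial.
\end{definition}

Any $\beta$ satisfying these congruences is indeed a motion of degree $\nu$, since $\nabla q(v_i)\cdot v_i=3q(v_i)=0$ and $\nabla q\cdot F\in P_{\nu+2}$. Multiplying a motion by a form of degree $j$ gives a motion whose degree is greater by $j$.

\section{Deformation and specialization}

In this section $O=k[[\eps]]$ and $K=k((\eps))$. Let $\XX\to\Spec O$ be a flat proper family of reduced curves, with special fiber $X_0$ and generic fiber $X_K$. It is projective, since an ample line bundle on $X_0$ lifts. Let $\Gamma$ be admissible of defect $h$.

We first show that stiffness makes type $\Gamma$ stable under deformation.

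\begin{lemma}\label{lem:first-order}
Suppose $\Gamma$ is stiff. Let $\gamma$ be a $\Gamma$-parametrization over $k$, and write $A=A_k$ and $R=R_\gamma=k[[z]]/\mathfrak a$. Then every $\varphi\in\Hom_{k[[z]]}(\mathfrak a,R)$ has the form
\[
\varphi(f)=\nabla f(\gamma)\cdot b\qquad\text{for some } b\in R^N+(t^2A)^N .
\]
\end{lemma}

\begin{proof}
Each branch is smooth, so at its generic point the gradient embeds the conormal space of $\mathfrak a$ in $k((t))^N$. Hence $\varphi(f)=\nabla f(\gamma)\cdot b$ for some $b=(b_i)$ with $b_i\in k((t))^N$. We may change $b_i$ by any multiple of the derivative $\gamma_i'=v_i+O(t)$. Fix linear forms $\lambda_i$ with $\lambda_i(v_i)=1$, and use this freedom to normalize $b$ so that $\lambda_i(b_i)=0$.

Suppose that $b=\beta t^\nu+O(t^{\nu+1})$ with $\beta\neq0$ and $\nu\le 1$. By Lemma \ref{lem:structure}, each $q\in J$ is congruent modulo $(z)^4$ to some $\tilde q\in\mathfrak a$. Then
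\[
\varphi(\tilde q)=dq(\beta)\,t^{\nu+2}+O(t^{\nu+3})
\]
lies in $R$, so $dq(\beta)\in E_{\nu+2}$. By stiffness, $\beta_i\equiv F(v_i)\pmod{kv_i}$ for some $F\in(P_\nu)^N$. Subtract $F(\gamma)\in R^N$ from $b$, change $\varphi$ accordingly, and normalize again. This raises the order of $b$. After finitely many steps $b\in(t^2A)^N$.
\end{proof}

\begin{proposition}\label{prop:open}
Suppose $\Gamma$ is stiff and $x\in X_0$ has type $\Gamma$. Then $\XX$ has a section through $x$ that meets the geometric generic fiber in a point of type $\Gamma$.
\end{proposition}

\begin{proof}
Write $\cR=\widehat\OO_{\XX,x}=O[[z]]/\mathfrak A$, in such a way that $\cR/\eps\cR$ is $R=k[[z]]/\mathfrak a$ as in Lemma \ref{lem:first-order}. We claim that after a change of coordinates $\cR=R_\gamma$ for a $\Gamma$-parametrization $\gamma$ over $O$.

Suppose that for some $m\ge1$ we have a $\Gamma$-parametrization $\gamma$ over $O$, lifting the given one, with $f(\gamma)\equiv 0\pmod{\eps^m}$ for all $f\in\mathfrak A$. For $m=1$ any lift will do. Since $A_O/R_\gamma$ is free, $f(\gamma)\in\eps^mR_\gamma$. By flatness $\mathfrak A/\eps\mathfrak A=\mathfrak a$, so reducing $\eps^{-m}f(\gamma)$ modulo $\eps$ defines an element of $\Hom(\mathfrak a,R)$. By Lemma \ref{lem:first-order} there are $F\in k[[z]]^N$ and $b\in(t^2A_k)^N$ such that
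\[
f(\gamma)\equiv\eps^m\,\nabla f(\gamma)\cdot\bigl(F(\gamma)+b\bigr)\pmod{\eps^{m+1}}\qquad\text{for all }f\in\mathfrak A .
\]
Replace $\gamma$ by $\gamma-\eps^mb$ and each $f(z)$ by $f(z-\eps^mF(z))$. Our supposition now holds for $m+1$. These corrections converge, giving a surjection $\cR\to R_\gamma$. It is an isomorphism modulo $\eps$, and its target is flat, so it is an isomorphism.

The ideal $\pp=(z)$ defines a section through $x$. The complete local ring of $X_K$ at this section is $\varprojlim_j(\cR/\pp^j)[1/\eps]$. By Lemma \ref{lem:structure}, it is the ring defined by $\gamma$ over $K$.
\end{proof}

The next proposition is where the bound on the embedding dimension enters. It does not require stiffness.

\begin{proposition}\label{prop:closed}
Suppose $h\le N-2$. Let $\sigma$ be a separating point of type $\Gamma$ on the geometric generic fiber of $\XX$, and let $x\in X_0$ be its specialization. If $X_0$ has embedding dimension at most $N$ at $x$, then $x$ has type $\Gamma$, and no other singular point of the geometric generic fiber specializes to $x$.
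\end{proposition}

\begin{proof}
Make a finite extension of $K$ so that $\sigma$ and its preimages $\sigma_1,\dots,\sigma_r$ in the normalization are $K$-points, and so that the tangent lines of the branches are $Kv_1,\dots,Kv_r$ in some $K$-basis of the tangent space at $\sigma$. We use the same letters for $K$-points and for the sections extending them.

\smallskip
\emph{Step 1: normalizing along $\sigma$.}
Let $\widetilde\XX\to\XX$ be the normalization. It is finite, and it is an isomorphism over the smooth locus of $\XX\to\Spec O$, which is dense in $X_0$. The special fiber $\widetilde X_0$ is a generically reduced Cartier divisor on a normal surface, so it is reduced. The map $\OO_{X_0}\to\OO_{\widetilde X_0}$ is injective, so $\OO_{\widetilde\XX}/\OO_\XX$ has no $\eps$-torsion.

Let $Y_K$ be the normalization of $X_K$ at $\sigma$ only. Define $\YY\to\XX$ by letting $\OO_\YY$ consist of the sections of $\OO_{\widetilde\XX}$ whose restriction to the generic fiber lies in $\OO_{Y_K}$. Then $\OO_{\widetilde\XX}/\OO_\YY$ has no $\eps$-torsion, so the special fiber $Y_0$ is reduced. The sheaf $\OO_\YY/\OO_\XX$ also has no $\eps$-torsion, and hence is supported on $\sigma$. The idempotents of $Y_K$ extend to $\widetilde\XX$, and therefore to $\YY$. As $\sigma$ is separating, the sections $\sigma_i$ of $\YY$ are disjoint.

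Put
\[
\cR=\widehat\OO_{\XX,x}\ \subseteq\ \cA=\prod_{y\mapsto x}\widehat\OO_{\YY,y}.
\]
The quotient $\cA/\cR$ is a finite free $O$-module.

\smallskip
\emph{Step 2: the first three powers of the ideal of $\sigma$ are saturated.}
Let $\pp\subseteq\cR$ be the ideal of $\sigma$. Since $\cR/\pp=O$, the module $\pp/\eps\pp$ is the maximal ideal of $\widehat\OO_{X_0,x}$. By hypothesis and Nakayama's lemma, $\pp$ is generated by $N$ elements $z_1,\dots,z_N$. For $j\le 2$, the $O$-module $\pp^j/\pp^{j+1}$ is thus generated by $\dim P_j$ monomials. It has rank $\dim P_j$, because $\sigma$ has type $\Gamma$. So it is free on these monomials. It follows that
\begin{equation}\label{eq:free}
\cA/\pp^j\ \text{ is a finite free $O$-module for } j\le 3 .
\end{equation}
Here $\pp^j$ is the ideal of $\cR$, not its extension to $\cA$.

Expansion at the points $\sigma_i$ of the generic fiber gives a map $\cA\to A_K$. Let $\mm\subseteq A_K$ be the maximal ideal of $\widehat\OO_{X_K,\sigma}$. Then $(\cA/\pp^3)[1/\eps]=A_K/\mm^3$. By \eqref{eq:free}, $\pp^3$ is the full preimage of $\mm^3$ in $\cA$. Since $t^4A_K\subseteq\mm^3$, we conclude that
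\begin{equation}\label{eq:four}
\text{$\pp^3$ contains every element of $\cA$ vanishing to order at least $4$ at all $\sigma_i$.}
\end{equation}

\smallskip
\emph{Step 3: the limit has $r$ smooth branches.}
If a point $y$ over $x$ lay on none of the $\sigma_i$, its idempotent would belong to $\pp^3$ by \eqref{eq:four}. This is impossible, so $\cA=\prod_{i=1}^r\cA_i$, with one factor for each $\sigma_i$. Let $B_i=\cA_i/\eps\cA_i$. It is a reduced one-dimensional local ring; call its maximal ideal $\nn$. The elements of $\cA_i$ vanishing to order at least $4$ at $\sigma_i$ form an ideal with free quotient of rank $4$. So \eqref{eq:four} gives
\[
\dim_k B_i/\nn^3\le\dim_k B_i/\pp^3B_i\le 4 .
\]
Thus $\nn/\nn^2$ or $\nn^2/\nn^3$ is one-dimensional. In either case a power of $\nn$ is principal, so $B_i$ has multiplicity one and is regular. The same inequality now forces $\pp B_i=\nn$.

Consequently $\YY$ is smooth over $O$ above $x$. Since $Y_K\to X_K$ is an isomorphism away from $\sigma$, no other singular point specializes to $x$. Moreover we can write $\cA_i=O[[t]]$, where $t$ cuts out $\sigma_i$, and in this ring
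\[
z=u_it+O(t^2),\qquad u_i\in O^N,
\]
where the reduction $\bar u_i\in k^N$ is nonzero.

\smallskip
\emph{Step 4: the limiting tangent lines lie on at most $h$ independent quadrics.}
By \eqref{eq:free}, the inclusion $\pp^2/\pp^3\to t^2\cA/\pp^3$ has free cokernel. Reducing modulo $\eps$ gives an injection of $P_2$ into the middle term of the exact sequence
\[
0\to(t^3\cA/\pp^3)\otimes_O k\to(t^2\cA/\pp^3)\otimes_O k\to k^r\to 0 .
\]
The left term has dimension $\dim_K t^3A_K/\mm^3=h$. The induced map $P_2\to k^r$ is evaluation at the $\bar u_i$, so its kernel has dimension at most $h$.

\smallskip
\emph{Step 5: the tangent lines do not degenerate.}
There is $M\in\mathrm{GL}_N(K)$ such that $u_i$ is proportional to $Mv_i$ for all $i$. Scale $M$ so that it has entries in $O$ and its reduction $\bar M$ has rank $a\ge1$. Consider the filtration
\[
U_j=\{v\in k^N: Mv\in\eps^jO^N\},\qquad k^N=U_0\supseteq U_1\supseteq\cdots,\qquad \textstyle\bigcap_jU_j=0 .
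\]
Reducing $\eps^{-j}Mv$ modulo $\eps$ gives linear injections $U_j/U_{j+1}\to k^N$, and each $\bar u_i$ lies in the image of one of them. Let $L$ be the image for $j=0$ and $L'$ the sum of the other images. Then $\dim L=a$, $\dim L'\le N-a$, and every $\bar u_i$ lies in $L\cup L'$. The quadrics vanishing on $L\cup L'$ form a space of dimension at least
\[
\binom{N+1}{2}-\binom{a+1}{2}-\binom{N-a+1}{2}=a(N-a).
\]
If $a<N$, this is at least $N-1>h$, contradicting Step 4. So $\bar M$ is invertible and $\bar u_i$ is proportional to $\bar Mv_i$. The ring $\widehat\OO_{X_0,x}=\cR/\eps\cR$ embeds in $\cA/\eps\cA=A_k$ and is topologically generated by $z_1,\dots,z_N$. Hence $x$ has type $\Gamma$.
\end{proof}

\section{Stiff configurations of small defect}

Let $N=p>30000$ be a prime with $p\equiv2\pmod 3$. Let $\chi$ be the quadratic character of $\FF_p$, with $\chi(0)=0$; then $\chi(-3)=-1$. Fix a primitive $p$th root of unity $\zeta\in k$. We index the coordinates $z_x$ and the standard basis vectors $e_x$ of $k^N$ by $x\in\FF_p$.

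\begin{definition}
For $\Sigma\subseteq\FF_p$, let $\Gamma_\Sigma$ be the configuration consisting of the $p^2+|\Sigma|$ vectors
\[
v_{a,b}=\bigl(\zeta^{ax+bx^2}\bigr)_{x\in\FF_p}\quad(a,b\in\FF_p),\qquad\qquad e_x\quad(x\in\Sigma).
\]
\end{definition}

For $k=\mathbb C$ and $\Sigma=\FF_p$, this is the standard system of $p+1$ mutually unbiased bases \cite{Ivanovic,WF}, up to scaling. We will omit between $2$ and $p/10$ of the vectors $e_x$.

Put $s(x)=(x,x^2)\in\FF_p^2$. For a multiset $T$ of elements of $\FF_p$, write $s(T)=\sum_{x\in T}s(x)$ and $z_T=\prod_{x\in T}z_x$. We use two elementary facts.
\begin{enumerate}
\item[(a)] The sum $s(x)+s(y)$ determines the multiset $\{x,y\}$. So each nonzero element of $\FF_p^2$ is a difference $s(x)-s(y)$ in at most one way.
\item[(b)] The number of ordered triples $T$ with $s(T)=\eta$ is $1$ if $\eta\in 3s(\FF_p)$, and $p+1$ otherwise.
\end{enumerate}
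The first is the classical Sidon property of the parabola \cite{ET}. For the second, subtract the mean from the triple. The sum of squares becomes the form $2(y^2+yy'+y'^2)$, which is anisotropic. It takes the value $0$ once and each other value $p+1$ times.

For $\eta=(\eta_1,\eta_2)\in\FF_p^2$, let $[\eta]$ be the function on $\Gamma_\Sigma$ equal to $\zeta^{a\eta_1+b\eta_2}$ at $v_{a,b}$ and to $0$ at each $e_x$. For $x\in\Sigma$, let $1_x$ be the indicator function of $e_x$. These functions form a basis of $k^r$. A nonconstant monomial $z_T$ evaluates to $[s(T)]+1_x$ if it is a power of $z_x$ with $x\in\Sigma$, and to $[s(T)]$ otherwise.

\begin{lemma}\label{lem:admissible}
The configuration $\Gamma_\Sigma$ is admissible of defect $|\Sigma|$, and $g(\Gamma_\Sigma)=3\binom p2+3|\Sigma|$. The space $J$ is spanned by the binomials $z_T-z_{T'}$, where $T\ne T'$ are multisets of size three with $s(T)=s(T')$. A function lies in $E_3$ if and only if its coefficients of $[3s(x)]$ and $1_x$ agree for every $x\in\Sigma$.
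\end{lemma}

\begin{proof}
Fact (a) shows that $P_2\to k^r$ is injective. Fact (b) gives the descriptions of $J$ and $E_3$.

Given $\eta$, the condition $\eta-s(x)\in3s(\FF_p)$ reads $3(\eta_2-x^2)=(\eta_1-x)^2$, so it holds for at most two $x$. Choosing any other $x$ and using (b), we get a quartic monomial, not a pure power, that evaluates to $[\eta]$. Then $z_x^4$ shows that $1_x\in E_4$. So $E_4=k^r$. The genus follows from \eqref{eq:genus}.
\end{proof}

Stiffness will reduce to a functional equation. If $\ell=(\alpha,\alpha')\in\FF_p^2$ has $\alpha\ne0$, there are unique $x_\ell,y_\ell\in\FF_p$ with $\ell=s(x_\ell)-s(y_\ell)$. If $\alpha=0$ and $\ell\ne0$, there are no such elements, and conditions below that mention $x_\ell$ or $y_\ell$ are to be omitted.

\begin{lemma}\label{lem:functional}
Let $\ell\ne0$, and for $x\in\FF_p$ put
\[
\cT_x=\{(y,y',y'')\in\FF_p^3: s(y)+s(y')+s(y'')=3s(x)-\ell\}.
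\]
Let $c:\FF_p\to k$ satisfy $\sum_yc(y)=0$ and $c(y_\ell)=0$. Suppose that $c(y)+c(y')+c(y'')$ is constant on $\cT_x$ for all but at most $p/10+1$ values of $x$. Then $c=0$.
\end{lemma}

\begin{proof}
Once the exceptional values of $x$ are fixed, the hypotheses are linear equations with integer coefficients. So we may assume that $c$ is real-valued. Write $\|c\|^2=\sum_y c(y)^2$ and $\ell=(\alpha,\alpha')$, and put
\begin{gather*}
\Delta(y)=2\alpha y+\alpha^2-\alpha',\\
F_y(X)=-3(X-y-\alpha)^2+2\Delta(y),\qquad D_y(X)=-3(X-y-\alpha)^2+6\Delta(y).
\end{gather*}
For fixed $x$ and $y$, the equations of $\cT_x$ determine $y'+y''$ and say that $(y'-y'')^2=F_y(x)$. They therefore have $1+\chi(F_y(x))$ solutions $(y',y'')$. For fixed $y$ and $y'$, eliminating $y''$ leaves a quadratic equation in $x$ of discriminant $4D_y(y')$. So there are $1+\chi(D_y(y'))$ solutions $(x,y'')$.

The function $\Delta$ vanishes only at $y_\ell$. For $y\ne y_\ell$, the $F_y$ are thus pairwise distinct separable quadratics with leading coefficient $-3$. In particular $\sum_x\chi(F_y(x))=-\chi(-3)=1$.

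Weil's bound \cite[Theorem 5.41]{LN} states that $|\sum_x\chi(f(x))|\le(\deg f-1)\sqrt p$ if $f$ is not a constant multiple of a square. Applying it to the products of two distinct $F_y$, we get
\begin{equation}\label{eq:weil}
\sum_x\Bigl(\sum_yc(y)\chi(F_y(x))\Bigr)^2\le p\|c\|^2+3\sqrt p\,\Bigl(\sum_y|c(y)|\Bigr)^2\le4p^{3/2}\|c\|^2 .
\end{equation}
The same estimate holds with $D_y$ in place of $F_y$.

Let $Q_x=\sum_{\cT_x}\bigl(c(y)+c(y')+c(y'')\bigr)^2$. Expand the square and use $\sum c=0$. By Cauchy--Schwarz and \eqref{eq:weil} for $D_y$,
\begin{equation}\label{eq:lower}
\sum_xQ_x=3(p+1)\|c\|^2+6\sum_{y,y'}c(y)c(y')\chi(D_y(y'))\ge(3p-12p^{3/4})\|c\|^2 .
\end{equation}

Call $x$ \emph{good} if $|\cT_x|=p+1$ and $c(y)+c(y')+c(y'')$ is constant on $\cT_x$. By (a) and (b), the first condition fails for at most one $x$. So at most $p/10+2$ values are not good. For good $x$,
\[
Q_x=\frac1{p+1}\Bigl(\sum_{\cT_x}\bigl(c(y)+c(y')+c(y'')\bigr)\Bigr)^2=\frac9{p+1}\Bigl(\sum_yc(y)\chi(F_y(x))\Bigr)^2 .
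\]
By \eqref{eq:weil}, these terms sum to at most $36\sqrt p\,\|c\|^2$. For any $x$, we have $Q_x\le9\sum_{\cT_x}c(y)^2\le18\|c\|^2$. If $c\ne0$, comparison with \eqref{eq:lower} gives
\[
3p-12p^{3/4}\le36\sqrt p+18(p/10+2),
\]
that is, $1.2\le12p^{-1/4}+36p^{-1/2}+36p^{-1}$. For $p>30000$ the right side is less than $1.13$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:stiff}
If $p-|\Sigma|\le p/10$, then $\Gamma_\Sigma$ is stiff.
\end{proposition}

\begin{proof}
Let $\beta$ be a motion of degree $\nu\le1$. On the vectors $v_{a,b}$, expand the $y$th coordinate of $\beta$ as
\[
\sum_{\ell\in\FF_p^2}c_\ell(y)\,[s(y)+\ell].
\]
For $x\in\Sigma$ and $y\ne x$, let $b_{xy}$ be the $y$th coordinate of $\beta$ at $e_x$. Put $c_\ell(T)=\sum_{y\in T}c_\ell(y)$. If $z_T$ is a cubic monomial other than a cube, then
\begin{equation}\label{eq:dz}
dz_T(\beta)=\sum_\ell c_\ell(T)\,[s(T)+\ell]+
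\begin{cases}b_{xy}1_x&\text{if }T=\{x,x,y\}\text{ with }x\in\Sigma,\\0&\text{otherwise.}\end{cases}
\end{equation}
Adding $[\ell](v)\,v$ to $\beta$ at each $v\in\Gamma_\Sigma$ is a trivial change in every degree. It adds $1$ to the function $c_\ell$.

We first observe that if all $c_\ell$ vanish and $\nu\in\{0,1\}$, then $\beta$ is trivial. Let $x\in\Sigma$, $y\ne x$, and $T=\{x,x,y\}$. By (b) there is $T'\ne T$ with $s(T')=s(T)$, and $T'$ is not of the form $\{x,x,y'\}$. For $q=z_T-z_{T'}$, the function $dq(\beta)$ vanishes on all $v_{a,b}$ and has value $b_{xy}$ at $e_x$. An element of $E_2$ or $E_3$ that vanishes on all $v_{a,b}$ is zero. So $b_{xy}=0$.

\smallskip
\emph{The case $\nu=1$.}
The linear vector field $z_xe_y$ changes just one of the numbers $c_\ell(y')$, namely the one with $y'=y$ and $\ell=s(x)-s(y)$. After subtracting a trivial motion, we may therefore assume that $c_0=0$, and that $c_\ell(y_\ell)=0$ and $\sum_yc_\ell(y)=0$ for $\ell\neq0$.

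Fix $\ell\ne0$ and $x\in\Sigma$ with $x\ne x_\ell$. Let $T\neq T'$ have sum $s(T)=s(T')=3s(x)-\ell$. Neither is of the form $\{x,x,y\}$. By \eqref{eq:dz}, the coefficient of $1_x$ in $d(z_T-z_{T'})(\beta)$ is zero, while that of $[3s(x)]$ is $c_\ell(T)-c_\ell(T')$. These agree by Lemma \ref{lem:admissible}. Thus $c_\ell$ satisfies the hypotheses of Lemma \ref{lem:functional} and vanishes. So $\beta$ is trivial.

Undoing the normalization, we have also shown the following: for any motion of degree $1$ and any $\ell\ne0$, the function $c_\ell$ is constant away from $y_\ell$.

\smallskip
\emph{The case $\nu=0$.}
For each $u\in\FF_p$, the product $z_u\beta$ is a motion of degree $1$, and its coefficient function of index $\ell+s(u)$ is $c_\ell$. Suppose $c_\ell$ is not constant. By the previous case it is constant away from a unique point $y$, and $s(y)+\ell+s(u)\in s(\FF_p)$ for all $u$ with $\ell+s(u)\ne0$. By (a), this forces $s(y)+\ell=0$. Then $c_\ell(y)$ is the coefficient of $[0]$, and it can be adjusted by the constant vector field $e_y$. So after subtracting a trivial motion all $c_\ell$ vanish, and $\beta$ is trivial.

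\smallskip
\emph{The case $\nu<0$.}
Given $v\in\Gamma_\Sigma$, choose $v',v''\in\Gamma_\Sigma$ so that $v,v',v''$ are linearly independent. Choose a linear form $\lambda$ with $\lambda(v)=1$ and $\lambda(v')=\lambda(v'')=0$. The motion $\lambda^{-\nu}\beta$ has degree $0$, so it is congruent to a constant vector. That vector lies in $kv'\cap kv''=0$. Hence the value of $\beta$ at $v$ lies in $kv$.
\end{proof}

\section{Disconnectedness}

Let $\Gamma_1,\dots,\Gamma_s$ be admissible configurations in $k^N$. We say that a reduced, connected, proper curve has \emph{type $(\Gamma_1,\dots,\Gamma_s)$} if it has genus $\sum_jg(\Gamma_j)$ and has distinct points of types $\Gamma_1,\dots,\Gamma_s$.

Such curves exist with embedding dimension $N$. The union $C_\Gamma\subseteq\PP^N$ of the lines through the origin spanned by the vectors of $\Gamma$ has type $(\Gamma)$. Joining $C_{\Gamma_1},\dots,C_{\Gamma_s}$ in a chain by $s-1$ nodes gives a curve of type $(\Gamma_1,\dots,\Gamma_s)$.

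\begin{theorem}\label{thm:criterion}
Let $\Gamma_1,\dots,\Gamma_s$ be stiff admissible configurations in $k^N$, each of defect at most $N-2$, and let $g=\sum_jg(\Gamma_j)$. Then the curves of type $(\Gamma_1,\dots,\Gamma_s)$ in $\UU^{\le N}_{g,n}$ form a nonempty union of connected components.
\end{theorem}

\begin{proof}
In an algebraic stack locally of finite type over $k$, any two $k$-points of the same connected component are joined by a chain of maps from smooth connected curves. So consider a family in $\UU^{\le N}_{g,n}$ over a smooth connected curve $B$, and suppose that one closed fiber has the given type. We must show that all closed fibers do.

Apply Proposition \ref{prop:open} over the complete local ring of $B$ at the given point. It shows that the geometric generic fiber has type $(\Gamma_1,\dots,\Gamma_s)$. Its $s$ distinguished points are separating, by Lemma \ref{lem:genus}. Now apply Proposition \ref{prop:closed} over the complete local ring at any other closed point of $B$. The distinguished points specialize to distinct points of types $\Gamma_1,\dots,\Gamma_s$, as required.
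\end{proof}

The results of the introduction follow.

\begin{proof}[Proof of Theorem \ref{thm:main}]
For each integer $j$ with $2\le j\le N/10$, choose $\Sigma_j\subseteq\FF_N$ of size $N-j$. By Lemma \ref{lem:admissible} and Proposition \ref{prop:stiff}, the configuration $\Gamma_{\Sigma_j}$ is stiff and admissible. Its defect is $N-j\le N-2$ and its genus is
\[
g_j=3\Bigl(\binom{N+1}{2}-j\Bigr).
\]
By Theorem \ref{thm:criterion}, each expression $g=\sum_j m_jg_j$ of a positive integer $g$, with integers $m_j\ge0$, gives a nonempty union of connected components of $\UU^{\le N}_{g,n}$. Its curves have $m_j$ points of type $\Gamma_{\Sigma_j}$ for each $j$. These components contain no smooth curve, and hence no limit of smooth curves. This proves (1).

By Lemma \ref{lem:genus}, $m_j$ is exactly the number of singular points of genus $g_j$ on such a curve. So different expressions give disjoint unions of components. The numbers $g_j/3$ are $\lfloor N/10\rfloor-1$ consecutive integers, and in particular have greatest common divisor $1$. For $g$ divisible by $3$, the number of expressions is therefore asymptotic to a positive constant times $g^{\lfloor N/10\rfloor-2}$. This proves (2).
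\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hilb}]
Let $\Gamma=\Gamma_{\Sigma_2}$, with $r$ vectors. By Theorem \ref{thm:criterion}, every curve in the connected component of $C_\Gamma$ is non-smoothable and has a point of type $\Gamma$. The multiplicity $r$ of this point equals the degree of the curve. So the curve is a union of $r$ lines through the point, and their directions are projectively equivalent to $\Gamma$. It thus lies in the $\mathrm{PGL}_{N+1}$-orbit of $C_\Gamma$. This orbit is connected, so it is the whole component.
\end{proof}

\end{document}
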